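\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\dist}{dist}
\newcommand{\lip}{\mathrm{Lip}}
\newcommand{\fix}{\mathrm{Fix}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\ZZ{\mathcal{Z}}

\title[Sharp embedding theorem for amenable linear groups]
{The sharp dynamical embedding theorem for actions of amenable linear groups and metabelian groups}
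\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $G$ be a countable group whose finitely generated subgroups are virtually nilpotent-by-nilpotent, for instance an amenable linear group, a polycyclic group or a metabelian group. We prove that every action of $G$ on a compact metrizable space with dynamical dimension less than $n/2$ embeds into the shift on $([0,1]^n)^G$, and that a generic observable gives an embedding. The constant is optimal, and there is no other hypothesis on the action. This extends Shi's theorem for $\Z$ to a class containing many groups of exponential growth. As an application we obtain a Lipschitz Bebutov--Kakutani theorem for disconnected Lie groups.
\end{abstract}

\maketitle

\section{Introduction}\label{section: introduction}

The theorem of Bebutov and Kakutani \cite{Beb40,Kak68} says that a flow on a compact metrizable space can be recovered from a single real observable, provided that its fixed points can be. Gutman, Jin and Tsukamoto \cite{GJT19} showed that the observed signals may be taken one-Lipschitz. Their refinement was extended to $\R^k$ in \cite{GHT25}, and to all connected Lie groups by Gutman, Huo and Ouyang \cite{GHO26}. The last paper points out that the statement is false for disconnected groups and that the problem is much harder for discrete ones. In the discrete case each group element supplies only finitely many coordinates, and one has to determine how many are needed. We first recall what is known about this question.

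Mean dimension \cite{Gro99,LW00} gives a lower bound. Improving a theorem of Lindenstrauss \cite{Lin99}, Gutman and Tsukamoto \cite{GT20} proved that a minimal $\Z$-action of mean dimension less than $n/2$ embeds into the shift on $([0,1]^n)^{\Z}$. The constant is optimal by \cite{LT14}. The same bound suffices for $\Z^k$-actions with the marker property \cite{GQT19}, and for free actions of amenable groups with the uniform Rokhlin property and comparison \cite{Nar24,GL26}. All these results rely on tilings of the orbits. Some such hypothesis is unavoidable: Dranishnikov and Levin \cite{DL25} constructed a free $\Z$-action of mean dimension zero which embeds into no cubical shift.

Meyerovitch \cite{Mey26} then introduced the dynamical dimension $\dim(X,G)$, which accounts for mean dimension, for periodic points and for the example of \cite{DL25}. For any countable group, he showed that $\dim(X,G)<n/2$ yields an equivariant map into $([0,1]^n)^G$ which is an isomorphism with respect to every invariant measure. This map is injective if the action is distal. For $G=\Z$, Shi \cite{Shi26} proved that the same inequality always yields an embedding. His proof uses generic convolution operators and a matching argument based on the linear order of $\Z$.

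In this paper we prove the sharp embedding theorem for all actions of a large class of groups. Let $I=[0,1]$. A \emph{$G$-action} $(X,G)$ is a continuous action of $G$ on a nonempty compact metrizable space $X$. The \emph{orbit map} of an observable $f\in C(X,\R^n)$ is defined by
\[
 J_f(x)(g)=f(gx)\qquad(x\in X,\ g\in G).
\]
It is equivariant for the right argument shift $(gu)(h)=u(hg)$. A group is \emph{metanilpotent} if it has a nilpotent normal subgroup with nilpotent quotient, and \emph{virtually metanilpotent} if it has a metanilpotent subgroup of finite index.

\begin{theorem}[Main theorem]\label{theorem: main}
Let $G$ be a countable group whose finitely generated subgroups are virtually metanilpotent. Let $(X,G)$ be a $G$-action with $\dim(X,G)<n/2$. Then the maps $f\in C(X,I^n)$ for which $J_f\colon X\to(I^n)^G$ is an embedding form a dense $G_\delta$ set.

In particular, this holds when $G$ is an amenable subgroup of $\mathrm{GL}_m(K)$ for some field $K$, when $G$ is virtually polycyclic, and when $G$ is metabelian.
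\end{theorem}

The theorem thus covers $\Z^k$, nilpotent groups, lattices in simply connected solvable Lie groups, the Baumslag--Solitar groups $\mathrm{BS}(1,m)$, and the wreath products $(\Z/2\Z)\wr\Z^k$ and $\Z\wr\Z^k$. The action need not be free or minimal, and it need not have markers or comparison. Together with the properties of dynamical dimension recalled in Subsection \ref{subsection: dimension}, the theorem gives the following.

\begin{corollary}\label{corollary: main}
Let $G$ be as in Theorem \ref{theorem: main} and let $(X,G)$ be a $G$-action.
\begin{enumerate}
\item It embeds into $(I^n)^G$ for some $n$ if and only if $\dim(X,G)<\infty$. The least such $n\geq1$ lies between $\dim(X,G)$ and $\lfloor2\dim(X,G)\rfloor+1$.
\item If it has the small boundary property, then it embeds into $I^G$.
\item If it has the uniform Rokhlin property and $\mdim(X,G)<n/2$, then it embeds into $(I^n)^G$.
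\end{enumerate}
\end{corollary}

We now return to Lie groups. Given a compatible right-invariant metric on a Lie group $G$, let $\lip_1(G,I^n)$ be the space of maps $G\to I^n$ with one-Lipschitz coordinates, endowed with the compact-open topology. The tools of \cite{GHO26} reduce the embedding problem for this space to the discrete case, where Theorem \ref{theorem: main} applies.

\begin{theorem}\label{theorem: Lie}
Let $G$ be a second countable Lie group with identity component $G^\circ$, and put $\Gamma=G/G^\circ$. Let $(X,G)$ be a $G$-action and let $A=\fix(X,G^\circ)$ be the set of points fixed by $G^\circ$. Then $X$ equivariantly embeds into $\lip_1(G,I^n)$ if and only if $A$ equivariantly embeds into $(I^n)^\Gamma$. In particular, it does so if $A$ is empty, or if $\Gamma$ satisfies the hypothesis of Theorem \ref{theorem: main} and $\dim(A,\Gamma)<n/2$.
\end{theorem}

The proof of Theorem \ref{theorem: main} uses no tilings. Fix a compact set of pairs of points to be separated. Along with the observable we keep a family of auxiliary functions which distinguishes the pairs not yet separated by the observable. The supports of these functions have a small density $\delta$ along orbits. The main new ingredient is Lemma \ref{lemma: squaring}: after an arbitrarily small perturbation of the observable, the auxiliary family can be replaced by one of density $O(\delta^2)$. After $k$ steps the density is of order $2^{-2^k}$. If the sets over which density is measured grew more slowly than $2^{2^k}$, the auxiliary functions would eventually vanish. F\o lner sets in $G$ may be much too large for this. We therefore control their size only modulo the next term of a normal series, and descend the series one factor at a time.

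\begin{remark}
For no group $G$ can the inequality in Theorem \ref{theorem: main} be weakened to $\dim(X,G)\leq n/2$. For the trivial action, $\dim(X,G)$ is the covering dimension of $X$, and an equivariant embedding into $(I^n)^G$ is the same as an embedding into $I^n$. The van Kampen--Flores complex of dimension $m$ does not embed into $I^{2m}$. For $G=\Z$ there are minimal examples for every $n$; see \cite{LT14} and \cite[Proposition 8.2]{Shi26}.
\end{remark}

We do not settle the case of a general amenable group. Our volume estimate fails when $G$ acts on an abelian factor through a group of exponential growth, as it does on the base group of $\Z\wr(\Z\wr\Z)$.

\begin{problem}
Does Theorem \ref{theorem: main} hold for all countable solvable groups, or even for all countable amenable groups?
\end{problem}

\section{Preliminaries}\label{section: preliminaries}

Until Section \ref{section: Lie}, $G$ is a countable discrete group with identity $e$. We fix a compatible metric $\dist$ on $X$ and use the maximum norm on $\R^n$.

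\subsection{Dynamical dimension}\label{subsection: dimension}
For a finite open cover $\mathcal V$ of $X$, put $\ord(\mathcal V,x)=\#\{V\in\mathcal V:x\in V\}-1$. The \textbf{dynamical dimension} is
\[
 \dim(X,G)=\sup_{\mathcal U}\ \inf_{\mathcal V}\ \sup_{\mu}\int_X\ord(\mathcal V,x)\,d\mu(x),
\]
where $\mathcal U$ runs over finite open covers, $\mathcal V$ over finite open covers refining $\mathcal U$, and $\mu$ over invariant Borel probability measures. It is monotone under equivariant embeddings, it vanishes exactly when the small boundary property holds, it equals $n$ for the shift on $(I^n)^G$, and it equals the mean dimension under the uniform Rokhlin property \cite[Proposition 3.1, Theorems 5.1, 8.1 and 9.2]{Mey26}. These four facts are needed only for Corollary \ref{corollary: main}.

The next two lemmas are standard; compare \cite{Shi26,GL26}.

\begin{lemma}\label{lemma: averages}
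Let $G$ be amenable and let $\kappa\colon X\to\R$ be bounded and upper semicontinuous. Suppose that $\int\kappa\,d\mu<b$ for every invariant probability measure $\mu$. Then there is a nonempty finite $W\subset G$ such that $\sum_{w\in W}\kappa(wx)\leq b|W|$ for all $x\in X$.
\end{lemma}

\begin{proof}
Otherwise the inequality fails for each member $W_j$ of a left F\o lner sequence, at some point $x_j$. A weak-$*$ limit point $\mu$ of the measures $|W_j|^{-1}\sum_{w\in W_j}\delta_{wx_j}$ is invariant, and $\int\kappa\,d\mu\geq b$ by upper semicontinuity.
\end{proof}

We say that $f$ \textbf{separates} the pair $(x,y)$ if $J_f(x)\neq J_f(y)$.

\begin{lemma}\label{lemma: open}
If $P\subset X\times X$ is compact, then the set $\mathcal O(P)$ of all $f\in C(X,\R^n)$ separating every pair in $P$ is open.
\end{lemma}

\begin{proof}
Let $f\in\mathcal O(P)$. By compactness there are a finite $F\subset G$ and $\varepsilon>0$ such that $\max_{g\in F}\|f(gx)-f(gy)\|>2\varepsilon$ on $P$. The $\varepsilon$-ball about $f$ lies in $\mathcal O(P)$.
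\end{proof}

\subsection{Tame normal series}
If $M$ is a normal subgroup of $G$ and $A\subset G$, we write $|A|_M$ for the cardinality of the image of $A$ in $G/M$. Let $T,H\subset G$ be finite symmetric sets containing $e$. For integers $k,L\geq1$ put
\[
 H_T(k,L)=\{t^{-1}ht:\ t\in T^k,\ h\in H\}^L,
\]
where $A^L$ denotes the set of products of $L$ elements of $A$. These sets are symmetric, and they increase with $k$ and $L$.

\begin{definition}
Let $M\subset N$ be normal subgroups of $G$. The factor $N/M$ is \textbf{tame} if for all finite symmetric sets $T\subset G$ and $H\subset N$ containing $e$ there is $a\geq1$ such that
\begin{equation}\label{eq: tame}
 \log|H_T(k,L)|_M\leq a(k+\log L)^a\qquad(k,L\geq1).
\end{equation}
A \textbf{tame series} is a finite chain $G=N_0\supset N_1\supset\dots\supset N_r=\{e\}$ of normal subgroups of $G$ with tame factors $N_i/N_{i+1}$.
\end{definition}

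\begin{lemma}\label{lemma: tame}
A finitely generated virtually metanilpotent group $G$ has a tame series.
\end{lemma}

\begin{proof}
Subgroups of metanilpotent groups are metanilpotent, so $G$ has a normal metanilpotent subgroup $G_0$ of finite index. Some term $N=\gamma_j(G_0)$ of its lower central series is nilpotent. The chain
\[
 G\supset G_0\supset\gamma_2(G_0)\supset\dots\supset\gamma_j(G_0)=N\supset\gamma_2(N)\supset\dots\supset\{e\}
\]
consists of normal subgroups of $G$. Its first factor is finite, hence tame. Each of the other factors is abelian, and $N$ acts trivially on it by conjugation. In such a factor, the elements $t^{-1}ht$ with $t\in T^k$ and $h\in H$ have at most $p(k)=|H|\,|T^k|_N$ distinct images. So the image of $H_T(k,L)$ has at most $(L+1)^{p(k)}$ elements. The group $G/N$ is finitely generated and virtually nilpotent, so $p(k)$ is bounded by a polynomial. This gives \eqref{eq: tame}.
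\end{proof}

\section{Quantized observables}\label{section: quantized}

The hypothesis on dimension is used only in this section.

\begin{definition}
A \textbf{quantized observable} is a map $f=(f_1,\dots,f_n)\in C(X,\R^n)$ together with closed sets $K_1,\dots,K_n\subset X$ such that each $f_c(K_c)$ is finite. A pair $(x,y)$ is \textbf{clear} if $x,y\in K_c$ for some $c$.

Let $\alpha$ be a finitely supported probability measure on $G$ and let $\eta>0$. A quantized observable is \textbf{$(\alpha,\eta)$-legible} if
\[
 \alpha\{g\in G:(gx,gy)\text{ is clear}\}\geq\eta\qquad\text{for all }x,y\in X.
\]
\end{definition}

Note that $\eta\leq1$. For a nonempty finite $E\subset G$, let $\alpha*E$ denote the law of $wh$, where $w$ has law $\alpha$ and $h$ is independent of $w$ and uniform on $E$. Applying the definition to the pairs $(hx,hy)$ shows that
\begin{equation}\label{eq: convolution}
 (\alpha,\eta)\text{-legible}\quad\Longrightarrow\quad(\alpha*E,\eta)\text{-legible}.
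\end{equation}

The following lemma is a form of the method of Kolmogorov and Ostrand \cite{Kol57,Ost65}, which has been applied to equivariant maps in \cite{Lev23,Mey26}. We include a proof.

\begin{lemma}\label{lemma: quantization}
Let $G$ be amenable and suppose that $\dim(X,G)<n/2$. There is $\eta>0$ with the following property. For every $u\in C(X,\R^n)$ and $\varepsilon>0$ there are $\alpha$ and an $(\alpha,\eta)$-legible quantized observable $f$ such that $\|f-u\|_\infty\leq\varepsilon$, and such that $\dist(x,y)<\varepsilon$ whenever $(x,y)$ is clear and $f(x)=f(y)$.
\end{lemma}

\begin{proof}
Fix $b$ with $\dim(X,G)<b<n/2$ and put $\eta=1-2b/n$. Choose an open cover $\mathcal V=\{V_1,\dots,V_m\}$ such that all the sets $V_j$ and $u(V_j)$ have diameter less than $\varepsilon/2$, and $\int\ord(\mathcal V,x)\,d\mu<b$ for all invariant $\mu$. Let $(\varphi_j)$ be a partition of unity with closed supports $\supp\varphi_j\subset V_j$. The function
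\[
 \kappa(x)=\#\{j:x\in\supp\varphi_j\}-1
\]
is upper semicontinuous and at most $\ord(\mathcal V,x)$. Let $W$ be given by Lemma \ref{lemma: averages}, and let $\alpha$ be uniform on $W$.

Choose rationally independent real numbers $a_{c,j}$ for $1\leq c\leq n$ and $1\leq j\leq m$. Choose $\theta>0$ so that every nontrivial linear combination of them with coefficients in $\{-1,0,1\}$ has absolute value greater than $n\theta$. Put $\psi_{c,j}=\exp(a_{c,j})\varphi_j$ and
\[
 K_{c,j}=\{x:\psi_{c,j}(x)\geq\exp(\theta)\,\psi_{c,j'}(x)\text{ for all }j'\neq j\},\qquad K_c=\bigcup_jK_{c,j}.
\]
The set $K_{c,j}$ is closed and contained in $\{\varphi_j>0\}\subset V_j$. For fixed $c$ these sets are pairwise disjoint. We claim that
\begin{equation}\label{eq: ostrand}
 \#\{c:x\notin K_c\}\leq\kappa(x).
\end{equation}
Suppose that $x\notin K_c$, and let $j$ maximize $\psi_{c,j}(x)$. Then there is $j'\neq j$ such that $\varphi_j(x)$ and $\varphi_{j'}(x)$ are positive and
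\[
 |a_{c,j}-a_{c,j'}+\log\varphi_j(x)-\log\varphi_{j'}(x)|<\theta.
\]
Draw one edge $\{j,j'\}$ for each such $c$. If the resulting multigraph had a cycle, summing along it would cancel the logarithms and contradict the choice of $\theta$. So it is a forest on at most $\kappa(x)+1$ vertices, which proves \eqref{eq: ostrand}.

For each $c$ choose distinct numbers $v_{c,1},\dots,v_{c,m}$ with $|v_{c,j}-u_c|\leq\varepsilon$ on $V_j$. The Tietze theorem gives $f_c\in C(X,\R)$ with $f_c=v_{c,j}$ on $K_{c,j}$ and $\|f_c-u_c\|_\infty\leq\varepsilon$. If $(x,y)$ is clear and $f(x)=f(y)$, then $x$ and $y$ lie in the same $K_{c,j}$, so $\dist(x,y)<\varepsilon$. If $(gx,gy)$ is not clear, then $\kappa(gx)+\kappa(gy)\geq n$ by \eqref{eq: ostrand}. By the choice of $W$, the set of such $g$ has $\alpha$-measure at most $2b/n=1-\eta$.
\end{proof}

\section{The squaring lemma}\label{section: squaring}

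In this section $G$ is an arbitrary countable group.

\begin{definition}
An \textbf{auxiliary family} is a finite family $\ZZ=(z_i)_{i\in\Lambda}$ of continuous functions $X\to[0,1]$. It \textbf{splits} the pair $(x,y)$ if $\{z_i(x),z_i(y)\}=\{0,1\}$ for some $i$. Its \textbf{load} is
\[
 \omega_\ZZ(x)=\#\{i\in\Lambda:z_i(x)>0\}.
\]
For a nonempty finite $E\subset G$ and $\delta>0$, the family is \textbf{$(E,\delta)$-sparse} if $\sum_{h\in E}\omega_\ZZ(hx)\leq\delta|E|$ for all $x\in X$. We say that $(f,\ZZ)$ \textbf{resolves} a set $P\subset X\times X$ if every pair in $P$ is separated by $f$ or split by $\ZZ$.
\end{definition}

If $\ZZ$ is $(E,\delta)$-sparse, then for every finite $A\subset G$ and every $x\in X$,
\begin{equation}\label{eq: counting}
 \sum_{g\in A}\omega_\ZZ(gx)\leq\frac1{|E|}\sum_{g\in E^{-1}A}\ \sum_{h\in E}\omega_\ZZ(hgx)\leq\delta|E^{-1}A|.
\end{equation}

\begin{lemma}\label{lemma: squaring}
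Let $P\subset X\times X$ be compact. Let $f$ be an $(\alpha,\eta)$-legible quantized observable with sets $K_1,\dots,K_n$, and let $\ZZ$ be an $(E,\delta)$-sparse auxiliary family such that $(f,\ZZ)$ resolves $P$. Put $S=(\supp\alpha)E^{-1}$. For every $\varepsilon>0$ there are $f'\in C(X,\R^n)$, an open set $R\subset X$ and an auxiliary family $\ZZ'$ with the following properties.
\begin{enumerate}
\item $\|f'-f\|_\infty<\varepsilon$, and $f'$ is a quantized observable with sets $K_c\setminus R$.
\item $(f',\ZZ')$ resolves $P$.
\item For every finite $A\subset G$ and $x\in X$,
\[
 \#\{g\in A:gx\in R\}\leq\delta\,|E^{-1}S^{-1}A|.
\]
\item For every finite $A\subset G$ and $x\in X$,
\[
 \sum_{g\in A}\omega_{\ZZ'}(gx)\leq\frac{4\delta^2}{\eta}\,|E^{-1}S^{-1}SA|.
\]
\end{enumerate}
\end{lemma}

The idea is to round $z_i(x)$ to $0$ or $1$ and to record the result at each point $sx$, $s\in S$, as a binary digit of a small perturbation of $f$. Continuity forces the rounding to fail on some set $R$. We use a different rounding threshold for each $s$, as in Kolmogorov's superposition theorem \cite{Kol57}, so that each nonzero value $z_i(x)$ causes at most one failure. The new auxiliary functions mark the points at which a true record has been lost, or a false record created, for many $s$.

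\begin{proof}
Write $\ZZ=(z_i)_{i\in\Lambda}$ and $\omega=\omega_\ZZ$. The probability measure $\beta=\alpha*E^{-1}$ has support $S$, and $f$ is $(\beta,\eta)$-legible by \eqref{eq: convolution}. For every $p\in X$,
\begin{equation}\label{eq: light}
 \sum_{s\in S}\beta(s)\,\omega(s^{-1}p)=\sum_w\frac{\alpha(w)}{|E|}\sum_{h\in E}\omega(hw^{-1}p)\leq\delta.
\end{equation}

\smallskip
\noindent\emph{Step 1: the code.}
Choose pairwise disjoint open intervals $U_s\subset(1/3,2/3)$ and nondegenerate closed intervals $I_s\subset U_s$, for $s\in S$. Let $\chi_s\colon[0,1]\to[0,1]$ be continuous, equal to $0$ to the left of $I_s$ and to $1$ to the right of $I_s$. Let $b_{s,i}$, for $(s,i)\in S\times\Lambda$, be distinct elements of $\{1,2,4,8,\dots\}$. Define
\begin{align*}
 \sigma(p)&=\sum_{(s,i)\in S\times\Lambda}b_{s,i}\,\chi_s\bigl(z_i(s^{-1}p)\bigr),\\
 R&=\{p:z_i(s^{-1}p)\in U_s\text{ for some }(s,i)\},\\
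 R^*&=\{p:z_i(s^{-1}p)\in I_s\text{ for some }(s,i)\}.
\end{align*}
The function $\sigma\geq0$ is continuous, $R$ is open, and $R^*\subset R$ is closed.

A \emph{list} is a subset $\mathcal L$ of $S\times\Lambda$. It is determined by the integer $[\mathcal L]=\sum_{(s,i)\in\mathcal L}b_{s,i}$. Call $\mathcal L$ \emph{light} if $\sum_{(s,i)\in\mathcal L}\beta(s)\leq\delta$. Let $\mathcal L(p)$ be the light list $\mathcal L$ with $|\sigma(p)-[\mathcal L]|<1/2$ if there is one, and the empty list otherwise. Thus $\mathcal L(p)$ is light for every $p$, and each set $\{p:(s,i)\in\mathcal L(p)\}$ is open. It contains the closed set
\[
 D_{s,i}=\{p:\sigma(p)=[\mathcal L]\text{ for some light list }\mathcal L\ni(s,i)\}.
\]
If $p\notin R^*$, then every $\chi_s(z_i(s^{-1}p))$ is $0$ or $1$, and the indices at which it is $1$ form a light list by \eqref{eq: light}. Hence
\begin{equation}\label{eq: decoding}
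 \sigma(p)=[\mathcal L(p)]\quad\text{and}\quad\mathcal L(p)=\{(s,i):\chi_s(z_i(s^{-1}p))=1\}\qquad(p\notin R^*).
\end{equation}

\smallskip
\noindent\emph{Step 2: the new observable.}
Let $\Omega$ be the open set of pairs $(x,y)$ such that, for some $i$, one of the numbers $z_i(x),z_i(y)$ is greater than $2/3$ and the other is less than $1/3$. No pair in the compact set $P\setminus\Omega$ is split by $\ZZ$, so $f\in\mathcal O(P\setminus\Omega)$. Put
\[
 f'_c=f_c+t\sigma\qquad(1\leq c\leq n).
\]
Using Lemma \ref{lemma: open}, choose $t>0$ so small that $f'\in\mathcal O(P\setminus\Omega)$, that $t\|\sigma\|_\infty<\varepsilon$, and that for every $c$ any two distinct elements of $f_c(K_c)$ differ by more than $t\|\sigma\|_\infty$. Since $\sigma$ takes finitely many values outside $R$, property (1) holds.

\smallskip
\noindent\emph{Step 3: the new auxiliary family.}
For $i\in\Lambda$ put
\begin{align*}
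 C_i^+&=\bigl\{x:z_i(x)\geq\tfrac23,\ \ \beta\{s:sx\in R^*\}\geq\tfrac\eta2\bigr\},\\
 O_i^+&=\bigl\{x:z_i(x)>\tfrac12,\ \ \beta\{s:sx\in R\}\geq\tfrac\eta2\bigr\},\\
 C_i^-&=\bigl\{x:z_i(x)\leq\tfrac13,\ \ \beta\{s:sx\in R^*\cap D_{s,i}\}\geq\tfrac\eta2\bigr\},\\
 O_i^-&=\bigl\{x:z_i(x)<\tfrac12,\ \ \beta\{s:sx\in R,\ (s,i)\in\mathcal L(sx)\}\geq\tfrac\eta2\bigr\}.
\end{align*}
As $S$ is finite, each condition involving $\beta$ is a finite union of finite intersections of the conditions inside the braces. Hence $C_i^\pm$ is closed and $O_i^\pm$ is open. Also $C_i^\pm\subset O_i^\pm$. Choose continuous functions $z_i^\pm\colon X\to[0,1]$ equal to $1$ on $C_i^\pm$ and to $0$ outside $O_i^\pm$. Let $\ZZ'$ consist of all the $z_i^+$ and $z_i^-$.

We prove (2). Suppose that $(x,y)\in P$ is not separated by $f'$. Then $(x,y)\in\Omega$, and by symmetry we may assume that $z_i(x)>2/3$ and $z_i(y)<1/3$ for some $i$. In particular $z_i^+(y)=0$ and $z_i^-(x)=0$. It therefore suffices to show that $x\in C_i^+$ or $y\in C_i^-$.

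Suppose that $x\notin C_i^+$. Then $\beta\{s:sx\in R^*\}<\eta/2$, so
\[
 S'=\{s\in S:(sx,sy)\text{ is clear for }f,\ sx\notin R^*\}
\]
satisfies $\beta(S')\geq\eta/2$. Let $s\in S'$, and choose $c$ with $sx,sy\in K_c$. Since $f'(sx)=f'(sy)$,
\[
 f_c(sx)-f_c(sy)=t\bigl(\sigma(sy)-\sigma(sx)\bigr).
\]
By the choice of $t$ both sides vanish. By \eqref{eq: decoding} we have $\sigma(sy)=\sigma(sx)=[\mathcal L(sx)]$, and $(s,i)\in\mathcal L(sx)$ because $\chi_s(z_i(x))=1$. Hence $sy\in D_{s,i}$, and in particular $(s,i)\in\mathcal L(sy)$. On the other hand $\chi_s(z_i(y))=0$, so \eqref{eq: decoding} forces $sy\in R^*$. Thus $sy\in R^*\cap D_{s,i}$ for all $s\in S'$, and $y\in C_i^-$.

\smallskip
\noindent\emph{Step 4: counting.}
For each $g\in A$ with $gx\in R$, choose $(s,i)$ with $z_i(s^{-1}gx)\in U_s$, and put $h=s^{-1}g$. The intervals $U_s$ are disjoint, so the pair $(h,i)$ determines $s$ and hence $g$. Moreover $z_i(hx)>0$. Therefore
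\[
 \#\{g\in A:gx\in R\}\leq\sum_{h\in S^{-1}A}\omega(hx),
\]
and (3) follows from \eqref{eq: counting}.

By the definition of $O_i^+$ and $O_i^-$, for every $p\in X$ we have
\[
 \omega_{\ZZ'}(p)\leq\frac2\eta\sum_{s\in S}\beta(s)\,\mathbf 1_R(sp)\Bigl(\omega(p)+\#\{i:(s,i)\in\mathcal L(sp)\}\Bigr).
\]
Take $p=gx$, sum over $g\in A$, and group the terms according to $h=sg$. This gives
\[
 \sum_{g\in A}\omega_{\ZZ'}(gx)\leq\frac2\eta\sum_{h\in SA}\mathbf 1_R(hx)\Bigl(\sum_{s\in S}\beta(s)\,\omega(s^{-1}hx)+\sum_{(s,i)\in\mathcal L(hx)}\beta(s)\Bigr).
\]
The first inner sum is at most $\delta$ by \eqref{eq: light}. The second is at most $\delta$ because $\mathcal L(hx)$ is light. Now (4) follows from (3) applied to $SA$.
\end{proof}

\section{Proof of the main theorem}\label{section: proof}

\subsection{Averaging sets}
To iterate Lemma \ref{lemma: squaring} we need a sequence of sets, each of which almost absorbs the earlier ones. Tameness lets us keep them small modulo $M$.

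\begin{lemma}\label{lemma: sets}
Let $G$ be amenable and let $N/M$ be a tame factor. Let $W\subset G$ and $E\subset N$ be nonempty finite sets, and put $\ell=|W^{-1}W|_N$. There are nonempty finite sets $E=E_0,E_1,E_2,\ldots\subset N$ such that $\log|E_k|_M$ is bounded by a polynomial in $k$ and, with $S_j=WE_jE_j^{-1}$,
\begin{equation}\label{eq: absorb}
 |E_j^{-1}S_j^{-1}S_jE_k|\leq4\ell\,|E_k|\qquad(0\leq j<k).
\end{equation}
\end{lemma}

\begin{proof}
Put $T=W^{-1}W$, and let $T_0\subset T$ be a set of $\ell$ representatives of the $N$-cosets meeting $T$. Let $H\subset N$ be a finite symmetric set containing $e$, $E$ and $T_0^{-1}T\cap N$. Write $H(k,L)=H_T(k,L)$, and let $a$ be as in \eqref{eq: tame}. We construct the sets $E_k$ together with integers $1=L_0\leq L_1\leq\cdots$ such that
\[
 E_k\subset H(k+1,L_k)M.
\]

Suppose that this has been done up to the index $k$, and let $j\leq k$. An element of $E_j^{-1}S_j^{-1}S_j$ has the form $g_1ug_2$, where $g_1\in E_j^{-1}E_jE_j^{-1}$, $u\in T$ and $g_2\in E_jE_j^{-1}$. Choose $t\in T_0$ with $t^{-1}u\in N$. Then
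\[
 g_1ug_2=t\,(t^{-1}g_1t)(t^{-1}u)g_2\in T_0\,H(k+2,6L_k)M.
\]
So there is a finite set $B\subset H(k+2,6L_k)M$ such that $E_j^{-1}S_j^{-1}S_j\subset T_0B$ for all $j\leq k$.

Put $v(m)=|H(k+2,6L_km)|_M$. By \eqref{eq: tame} we have $\log v(m)=o(m)$, so there is a least integer $m_k\geq1$ with $v(m_k+1)\leq2v(m_k)$. Put $L_{k+1}=6L_km_k$. Let $\Sigma$ and $\Sigma'$ be sets of representatives modulo $M$ in $H(k+2,6L_km_k)$ and in $H(k+2,6L_k(m_k+1))$, respectively. Then $|\Sigma'|\leq2|\Sigma|$, and $B\Sigma\subset\Sigma'M_0$ for some finite $M_0\subset M$. Since $M$ is amenable, there is a nonempty finite $Y\subset M$ with $|M_0Y|\leq2|Y|$. Put $E_{k+1}=\Sigma Y$. Then $E_{k+1}\subset H(k+2,L_{k+1})M$ and
\[
 |T_0BE_{k+1}|\leq\ell\,|\Sigma'|\,|M_0Y|\leq4\ell\,|\Sigma|\,|Y|=4\ell\,|E_{k+1}|.
\]
This completes the construction and proves \eqref{eq: absorb}.

It remains to estimate $\lambda_k=k+2+\log(6L_k)$. The minimality of $m_k$ gives $2^{m_k-1}\leq v(m_k)$, so
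\[
 (m_k-1)\log2\leq a(\lambda_k+\log m_k)^a\leq a\lambda_k^a(1+\log m_k)^a.
\]
Hence $\log m_k\leq C\log\lambda_k$ with $C$ independent of $k$. It follows that
\[
 \lambda_{k+1}=\lambda_k+1+\log(6m_k)\leq\lambda_k+C'\sqrt{\lambda_k}
\]
for another constant $C'$. Thus $\lambda_k=O(k^2)$, and $\log|E_k|_M\leq a\lambda_k^a=O(k^{2a})$.
\end{proof}

\subsection{Descent along a normal series}
Fix a compact set $P\subset X\times X$.

\begin{definition}\label{definition: admissible}
Let $N$ be a normal subgroup of $G$. A quantized observable $f$ is \textbf{$N$-admissible} if there are $\alpha$, $\eta$, $\delta$, a nonempty finite set $E\subset N$ and an auxiliary family $\ZZ$ such that $f$ is $(\alpha,\eta)$-legible, $\ZZ$ is $(E,\delta)$-sparse, $(f,\ZZ)$ resolves $P$, and
\[
 \delta\,|W^{-1}W|_N\leq\frac\eta{64},\qquad\text{where }W=\supp\alpha.
\]
\end{definition}

If $N=\{e\}$, then $E=\{e\}$ and $\delta<1$. The integer-valued function $\omega_\ZZ$ then vanishes, so $\ZZ$ splits no pair. Consequently,
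\begin{equation}\label{eq: end}
 \text{every $\{e\}$-admissible observable belongs to }\mathcal O(P).
\end{equation}

\begin{proposition}\label{proposition: descent}
Let $G$ be amenable and let $N/M$ be a tame factor. Every $N$-admissible observable is a uniform limit of $M$-admissible observables.
\end{proposition}

\begin{proof}
Let $f$ be $N$-admissible, with sets $K_c$ and with data as in Definition \ref{definition: admissible}. Let $\varepsilon>0$. Take $\ell$, $E_k$ and $S_k$ from Lemma \ref{lemma: sets}, and put
\[
 \alpha_k=\alpha*E_k,\qquad\delta_k=\frac{\eta}{32\ell}\,2^{-2^k}.
\]
Then $(\supp\alpha_k)E_k^{-1}=S_k$, and
\begin{equation}\label{eq: deltas}
 \delta\leq\delta_0,\qquad\delta_{k+1}=\frac{32\ell}{\eta}\,\delta_k^2,\qquad8\ell\sum_{j\geq0}\delta_j\leq\frac\eta2.
\end{equation}
We construct maps $f^{(k)}$, auxiliary families $\ZZ_k$ and open sets $R_j$ so that the following hold for every $k\geq0$.
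\begin{enumerate}
\item[(a)] $\|f^{(k)}-f\|_\infty<\varepsilon$, and $f^{(k)}$ is a quantized observable with sets $K_c\setminus\bigcup_{j<k}R_j$.
\item[(b)] $\ZZ_k$ is $(E_k,\delta_k)$-sparse, and $(f^{(k)},\ZZ_k)$ resolves $P$.
\item[(c)] $\#\{g\in A:gx\in R_j\}\leq\delta_j|E_j^{-1}S_j^{-1}A|$ for all $j<k$, all finite $A\subset G$ and all $x\in X$.
\end{enumerate}
Start with $f^{(0)}=f$ and $\ZZ_0=\ZZ$.

Suppose that (a)--(c) hold for $k$. We first check that $f^{(k)}$ is $(\alpha_k,\eta/2)$-legible. Let $j<k$ and $w\in W$. Since $w\in S_j$, (c) and \eqref{eq: absorb} give
\[
 \#\{g\in wE_k:gx\in R_j\}\leq\delta_j|E_j^{-1}S_j^{-1}S_jE_k|\leq4\ell\delta_j|E_k|.
\]
Averaging over $w$, we obtain $\alpha_k\{g:gx\in R_j\}\leq4\ell\delta_j$ for every $x\in X$. The pair $(gx,gy)$ is clear for $f^{(k)}$ if it is clear for $f$ and neither of its points lies in $\bigcup_{j<k}R_j$. By \eqref{eq: convolution} and \eqref{eq: deltas}, the set of such $g$ has $\alpha_k$-measure at least $\eta-8\ell\sum_j\delta_j\geq\eta/2$, as required.

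Now apply Lemma \ref{lemma: squaring} to $f^{(k)}$ and $\ZZ_k$, with parameters $\alpha_k$, $\eta/2$, $E_k$, $\delta_k$ and with tolerance $\varepsilon-\|f^{(k)}-f\|_\infty$. It produces $f^{(k+1)}$, $R_k$ and $\ZZ_{k+1}$. By its property (4) with $A=E_{k+1}$, and by \eqref{eq: absorb},
\[
 \sum_{g\in E_{k+1}}\omega_{\ZZ_{k+1}}(gx)\leq\frac{8\delta_k^2}{\eta}\cdot4\ell\,|E_{k+1}|=\delta_{k+1}|E_{k+1}|.
\]
Together with properties (1)--(3) of that lemma, this gives (a)--(c) for $k+1$.

We claim that $f^{(k)}$ is $M$-admissible for large $k$. Put $v_k=|E_k|_M$. Some coset $Mh$ contains at least $|E_k|/v_k$ elements of $E_k$. Put $E'=E_kh^{-1}\cap M$. For every $x\in X$,
\[
 \sum_{g\in E'}\omega_{\ZZ_k}(gx)\leq\sum_{g\in E_k}\omega_{\ZZ_k}(gh^{-1}x)\leq\delta_k|E_k|\leq\delta_kv_k|E'|.
\]
So $\ZZ_k$ is $(E',\delta_kv_k)$-sparse, with $E'\subset M$. The support $W_k=WE_k$ of $\alpha_k$ satisfies $|W_k^{-1}W_k|_M\leq|W|^2v_k^2$. Since $f^{(k)}$ is $(\alpha_k,\eta/2)$-legible, it is $M$-admissible as soon as
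\[
 \delta_k\,|W|^2v_k^3\leq\frac{\eta}{128}.
\]
This holds for large $k$, because $\log v_k$ grows at most polynomially, whereas $\log(1/\delta_k)\geq2^k\log2$.
\end{proof}

\subsection{Conclusion of the proof}
We prove a more general statement.

\begin{theorem}\label{theorem: general}
Let $G$ be a countable amenable group in which every finite subset lies in a subgroup having a tame series. Then the conclusion of Theorem \ref{theorem: main} holds for every $G$-action with $\dim(X,G)<n/2$.
\end{theorem}

\begin{proof}
Let $\eta$ be given by Lemma \ref{lemma: quantization}. We show that $\mathcal O(P)$ is dense in $C(X,\R^n)$ for two kinds of compact sets $P$.

First, for $m\geq1$ let
\[
 P_m=\{(x,y):\dist(gx,gy)\geq1/m\text{ for all }g\in G\}.
\]
An observable given by Lemma \ref{lemma: quantization} with $\varepsilon\leq1/m$ lies in $\mathcal O(P_m)$, because every pair has a clear translate. So $\mathcal O(P_m)$ is dense. Every pair of distinct points with finite orbits belongs to some $P_m$.

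Next, let $x_0\neq y_0$, where $x_0$ has an infinite orbit. Choose a finite set $E\subset G$ with $|E|\geq64/\eta$ such that the points $h^{-1}x_0$, $h\in E$, are distinct. Choose an open neighborhood $U$ of $x_0$ such that $y_0\notin\overline U$ and the sets $h^{-1}U$, $h\in E$, are pairwise disjoint. Let $z\colon X\to[0,1]$ be continuous, equal to $1$ near $x_0$ and to $0$ outside $U$. Then
\[
 P=z^{-1}(1)\times z^{-1}(0)
\]
is a compact neighborhood of $(x_0,y_0)$. The family $\ZZ=(z)$ splits every pair in $P$ and is $(E,1/|E|)$-sparse.

Given $u\in C(X,\R^n)$, use Lemma \ref{lemma: quantization} to approximate it by an $(\alpha,\eta)$-legible observable $f$. Let $G'$ be a subgroup which contains $E$ and $W=\supp\alpha$ and has a tame series $G'=N_0\supset\dots\supset N_r=\{e\}$. We now work with the action of the amenable group $G'$. Since $|W^{-1}W|_{N_0}=1$, the observable $f$ is $N_0$-admissible. Applying Proposition \ref{proposition: descent} $r$ times, we approximate $f$ by an $\{e\}$-admissible observable. By \eqref{eq: end}, its orbit map over $G'$, and hence its orbit map over $G$, distinguishes the two points of every pair in $P$. Thus $\mathcal O(P)$ is dense. The case where $y_0$ has an infinite orbit is symmetric.

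Every subspace of $X\times X$ is Lindel\"of, so countably many sets $P$ of these two kinds cover the complement of the diagonal. By Lemma \ref{lemma: open} and the Baire category theorem, the observables with injective orbit map are dense in $C(X,\R^n)$. They form a $G_\delta$ set, namely $\bigcap_m\mathcal O(\{(x,y):\dist(x,y)\geq1/m\})$. The set $C(X,(0,1)^n)$ is open in $C(X,\R^n)$ and dense in $C(X,I^n)$, so the same conclusions hold in $C(X,I^n)$. Finally, an injective orbit map is an embedding because $X$ is compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: main}]
The finitely generated subgroups of $G$ are virtually solvable, so $G$ is amenable. The first assertion now follows from Lemma \ref{lemma: tame} and Theorem \ref{theorem: general}.

Metabelian groups are metanilpotent. A finitely generated amenable linear group contains no non-abelian free group, so it is virtually solvable by the Tits alternative \cite{Tit72}. By theorems of Mal'cev, solvable linear groups \cite[Chapter 3]{Weh73} and polycyclic groups \cite[Chapter 2]{Seg83} have a subgroup of finite index whose commutator subgroup is nilpotent. This proves the second assertion.
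\end{proof}

\section{Disconnected Lie groups}\label{section: Lie}

We use three results of Gutman, Huo and Ouyang. In (B) and (C), $G^\circ$ is a nontrivial connected Lie group with a right-invariant Riemannian distance $\rho$.
\begin{enumerate}
\item[(A)] \cite[Lemma 3.4]{GHO26} Consider a continuous flow on $X$, a closed set $A$ of fixed points of the flow, and $h\in C(A,\R)$. Among the continuous extensions of $h$ to $X$ there is a dense $G_\delta$ set whose orbit maps distinguish any two distinct points that are not both fixed by the flow.
\item[(B)] \cite[Lemma 4.1]{GHO26} There are a Borel probability measure $\nu$ on $G^\circ$ and a constant $C$ such that the operator $Qu(g)=\int u(g'g)\,d\nu(g')$ is injective on bounded continuous functions, and $Qu$ is $C\|u\|_\infty$-Lipschitz with respect to $\rho$.
\item[(C)] \cite[Lemma 2.7]{GHO26} If $d$ is a compatible right-invariant metric on $G^\circ$, then there is $c>0$ with $d(g,e)\geq c\min\{\rho(g,e),1\}$ for all $g\in G^\circ$.
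\end{enumerate}

\begin{proof}[Proof of Theorem \ref{theorem: Lie}]
An equivariant embedding of $X$ into $\lip_1(G,I^n)$ sends the points of $A$ to functions which are constant on the cosets of $G^\circ$. Hence it restricts to an equivariant embedding of $A$ into $(I^n)^\Gamma$.

Conversely, such an embedding is the orbit map of some $h\in C(A,I^n)$. We construct an extension $q\in C(X,\R^n)$ of $h$ whose orbit map over $G$ is injective. If $G^\circ$ is trivial, take $q=h$. Otherwise choose finitely many one-parameter subgroups which generate $G^\circ$. Each point outside $A$ is moved by one of them. By (A) and the Baire category theorem, $h$ has an extension $f\in C(X,\R^n)$ whose orbit map over $G^\circ$ distinguishes any two distinct points that are not both in $A$. Put
\[
 q(x)=\int_{G^\circ}f(gx)\,d\nu(g).
\]
Then $q$ is continuous, $q=h$ on $A$, and $J_q(x)|_{G^\circ}=Q(J_f(x)|_{G^\circ})$ coordinatewise. By the injectivity of $Q$ and the choice of $h$, the orbit map $J_q$ is injective.

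Let $d$ be the given metric on $G$. There is a constant $C'$ such that
\[
 \|q(gx)-q(x)\|\leq C'd(g,e)\qquad(g\in G,\ x\in X).
\]
For $g\in G^\circ$ this follows from (B) and (C) and the boundedness of $q$. For $g\notin G^\circ$ it holds because $G^\circ$ is open, so that $d(g,e)$ is bounded away from zero. By right invariance, every $J_q(x)$ is $C'$-Lipschitz. For small $t>0$, the orbit map of $(1/2,\dots,1/2)+tq$ is therefore an equivariant embedding of $X$ into $\lip_1(G,I^n)$.

The last assertion follows by applying Theorem \ref{theorem: main} to $(A,\Gamma)$.
\end{proof}

\end{document}
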